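\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\kk}{\Bbbk}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\ms}{\operatorname{ss}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Reeb chords and non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove Arnold's chord conjecture for all Legendrian tori in the cosphere bundle of a closed manifold of non-positive curvature. Over a closed hyperbolic three-manifold we prove it for every Legendrian surface whose fundamental group has image of infinite index. Both results follow from a non-vanishing theorem for two completions of a sheaf attached to a Legendrian without chords.
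\end{abstract}
\tableofcontents

\section{Introduction}

In this paper we find Reeb chords of Legendrians in a cosphere bundle $S^*Q$ by passing to an infinite cover of $Q$. If a compact lift of the Legendrian has no chord, then it is the microsupport of sheaves that remain non-zero arbitrarily far away. When $Q$ has non-positive curvature, the stalks of these sheaves force chords between distant lifts. The Legendrian need not be orientable or fillable, its Maslov class is arbitrary, and the contact form may be degenerate.

Recall that a \emph{chord} of a Legendrian $\Lambda$ is a Reeb trajectory of positive length with both ends on $\Lambda$. The chord conjecture, which goes back to Arnold \cite{Ar}, predicts that every closed Legendrian in a closed contact manifold has a chord for every contact form. Mohnke proved it for boundaries of subcritical Stein domains \cite{Mo}, and Hutchings--Taubes proved it in dimension three \cite{HT}. In cosphere bundles, Bro\'ci\'c--Cant--Shelukhin proved it for conormal lifts of submanifolds \cite{BCS}. Bro\'ci\'c--Cant obtained further cases, for instance over tori, from Viterbo restriction and string topology \cite{BC}. We know of no earlier result that covers all Legendrian tori over a hyperbolic manifold of dimension at least three.

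Our hypothesis depends only on the homotopy class of the projection $\Lambda\to Q$. Let $B$ be a closed connected Riemannian manifold of non-positive sectional curvature, with universal cover $\wt B$. Call a subgroup $\Gamma_0\subset\pi_1(B)$ \emph{small} if one of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma_0$ acts cocompactly on a complete, connected, totally geodesic submanifold $Y\subsetneq\wt B$. We allow $Y$ to be a point.
\item[(b)] $B$ has dimension at least two and negative curvature, and $\Gamma_0$ is quasiconvex of infinite index.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $Q$ be a closed aspherical manifold and $f:Q\to B$ a smooth fibre bundle with connected fibre, for example the identity of $B$. Let $\Lambda\subset S^*Q$ be a closed connected Legendrian such that the image of $\pi_1(\Lambda)$ in $\pi_1(B)$ lies in a small subgroup. Then $\Lambda$ has a chord for every contact form defining the standard contact structure.
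\end{thm}

Known descriptions of subgroups in non-positive curvature turn this into the following statements.

\begin{thm}\label{thm:examples}
Let $Q$ be a closed connected manifold of non-positive curvature and $\Lambda\subset S^*Q$ a closed connected Legendrian. Then $\Lambda$ has a chord for every contact form in each of the following cases.
\begin{enumerate}
\item $\Lambda$ is a torus.
\item $\pi_1(\Lambda)$ is amenable and $Q$ is not flat.
\item $Q$ is a hyperbolic three-manifold and the image of $\pi_1(\Lambda)$ has infinite index in $\pi_1(Q)$.
\end{enumerate}
\end{thm}

We do not prove the conjecture for all Legendrians in $S^*Q$. In particular, the method does not apply when the image of $\pi_1(\Lambda)$ has finite index; see Section \ref{sec:remaining}.

The contact-topological input needs no curvature assumption. Write $\MS(F)$ for the microsupport of a sheaf $F$, viewed in the cosphere bundle, and $\phi_s$ for the Reeb flow.

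\begin{thm}\label{thm:nonvanish}
Let $X$ be a connected infinite cover of a closed real-analytic manifold $Q$, and equip $S^*X$ with a contact form lifted from $S^*Q$. Let $\Lambda_0\subset S^*X$ be a non-empty closed analytic Legendrian without chords. Then there is a map of sheaves $P\to G$ on $X$, whose cone is a local system, such that $\MS(P)=\MS(G)=\Lambda_0$ and
\begin{enumerate}
\item $\Hom(P,F')=0$ whenever $\MS(F')$ is disjoint from $\phi_s(\Lambda_0)$ for all $s\geq0$;
\item $\Hom(L,G)=0$ for every local system $L$;
\item neither $P$ nor $G$ has compact support.
\end{enumerate}
\end{thm}

The construction of $P$ and $G$ follows the description by Kuo--Li \cite{KL} of the two adjoints of microlocalization, which rests on Guillermou's doubling \cite{Gu} and Kuo's wrapping of sheaves \cite{Ku}. The cone of $P\to G$ plays the role of Rabinowitz Floer homology in the exact sequence of Cieliebak--Frauenfelder--Oancea \cite{CFO}. What we add is part (3), together with a product formula that computes the morphisms from $P$ to a distant translate of $G$ in terms of two stalks.

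\subsection*{Outline}
In Section \ref{sec:sheaves} we fix conventions (Subsection \ref{sub:setup}), study continuation maps (Subsection \ref{sub:cont}), and construct a sheaf whose microsupport is a given Legendrian without chords (Subsection \ref{sub:quant}). In Section \ref{sec:nonvanish} we prove Theorem \ref{thm:nonvanish} and the product formula. Theorems \ref{thm:main} and \ref{thm:examples} are proved in Section \ref{sec:curvature}. Section \ref{sec:remaining} explains where the method stops.

\section{Completing sheaves along a Reeb flow}\label{sec:sheaves}

\subsection{Sheaves on covering spaces}\label{sub:setup}

Let $X$ be a connected cover of a closed real-analytic manifold $Q$. Changing the sign of a contact form only reverses its chords, so we may assume that the form induces the standard co-orientation. It is then described by a positive function $h$, homogeneous of degree one, on the complement of the zero section in $T^*Q$. We lift $h$ to $X$. Its Hamiltonian flow is complete and induces the Reeb flow $\phi_s$ on $S^*X$. A closed Legendrian always means a compact one without boundary.

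Our coefficient ring is the commutative differential graded algebra
\[
\kk=\FF_2[t,t^{-1}],\qquad |t|=1,
\]
with zero differential. Every $\kk$-module is a direct sum of copies of $\kk$. In particular,
\begin{equation}\label{eq:field}
\Hom(A,A')\neq0\quad\text{whenever }A\neq0\text{ and }A'\neq0.
\end{equation}
A \emph{sheaf} is an object of the stable $\infty$-category of sheaves of $\kk$-modules. All functors are derived, and $\Hom$ is the complex of morphisms. A \emph{local system} is a locally constant sheaf of any rank. \emph{Constructible} means $\RR$-constructible with stalks of finite rank, and $\DD$ is Verdier duality. We use the microlocal theory of \cite{KS}; see \cite{RS, Ku, KL} for its extension to such coefficients.

Let $\ms(F)\subset T^*X$ be the microsupport of $F$, and let $\MS(F)\subset S^*X$ be the set of directions of its non-zero covectors. We recall three standard facts.
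\begin{enumerate}
\item[(S1)] $F$ is a local system if and only if $\MS(F)=\emptyset$. The microsupport of a cone, a direct sum or a product lies in the closure of the union of the microsupports of its terms.
\item[(S2)] Suppose that $\MS(F)\cap\MS(F')=\emptyset$. Then $\ms(\cHom(F,F'))\subset\ms(F')-\ms(F)$. If in addition $F$ is constructible, the natural map $\cHom(F,\kk_X)\otimes F'\to\cHom(F,F')$ is an isomorphism \cite[Proposition 5.4.14]{KS}.
\item[(S3)] Let $I$ be an open interval and write covectors on $X\times I$ as $(x,\xi,s,\tau)$. A sheaf with microsupport in $\{\tau=0\}$ is pulled back from $X$. If a sheaf has proper support over $I$ and its microsupport has no non-zero covector with $\xi=0$, then its direct image on $I$ is locally constant \cite[Propositions 5.4.4 and 5.4.5]{KS}.
\end{enumerate}
A sheaf is \emph{simple} along a smooth Legendrian component of its microsupport if its microstalks there are isomorphic to $\kk$.

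\begin{lemma}\label{lem:finite}
Suppose that $\MS(F)$ is a closed analytic Legendrian along which $F$ is simple. If one stalk of $F$ has finite rank, then $F$ is constructible.
\end{lemma}

\begin{proof}
The sheaf is weakly constructible by \cite[Theorem 8.4.2]{KS}, so the stalk $F_x$ is the complex of sections over a small ball around $x$. Let $D$ be a generic coordinate ball containing $x$. Enlarge the small ball to $D$ through the sublevel sets of a generic function without critical points in between. Its differential meets $\ms(F)$ transversely in finitely many points. By the microlocal Morse lemma and \cite[Proposition 7.5.3]{KS}, the cone of $\Gamma(D;F)\to F_x$ is a finite extension of microstalks. Hence either all stalks over $D$ have finite rank or none does. As $X$ is connected, the lemma follows.
\end{proof}

\subsection{Continuation maps}\label{sub:cont}

Let $\psi_s$ be a contact isotopy of $S^*X$, parametrized by an open interval $I$, with $\psi_{s_0}=\mathrm{id}$ and with homogeneous Hamiltonian $h_s\geq0$. By Guillermou--Kashiwara--Schapira \cite{GKS}, every sheaf $F$ on $X$ is the restriction to $s=s_0$ of a sheaf $\cF$ on $X\times I$ whose restrictions $F_s$ satisfy $\MS(F_s)=\psi_s(\MS(F))$, and for which the non-zero covectors of $\ms(\cF)$ satisfy
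\begin{equation}\label{eq:movie}
\xi\neq0,\qquad [x,\xi]\in\MS(F_s),\qquad \tau=-h_s(x,\xi).
\end{equation}
We call $(F_s)$ a \emph{non-negative family}. When $\psi_s=\phi_s$ we call it the \emph{Reeb family} of $F$.

Let $\pi:X\times I\to X$ be the projection. Since $\tau\leq0$ on $\ms(\cF)$, we have $\pi_!(\cF|_{X\times(a,c]})=0$ for $a<c$ in $I$. Therefore
\begin{equation}\label{eq:slice}
F_c\cong\pi_!\big(\cF|_{X\times(a,c)}\big)[1].
\end{equation}
Inclusions of open intervals give the \emph{continuation maps} $F_c\to F_{c'}$ for $c\leq c'$. If $I$ is unbounded above, set
\[
F_\infty=\varinjlim_cF_c=\pi_!\big(\cF|_{X\times(a,\infty)}\big)[1].
\]
The next two lemmas are variants of results in \cite{Ku, Zh}. We prove them because our sheaves do not have compact support.

\begin{lemma}\label{lem:limit}
Let $Z\subset S^*X$ be closed. Suppose that $h_s=h$ on $\MS(F_s)\setminus Z$ for all $s$. Then $\MS(F_\infty)\subset Z$. In particular, the limit of a Reeb family is a local system.
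\end{lemma}

\begin{proof}
Let $\cF'$ be the extension by zero of $\cF|_{X\times(a,\infty)}$ to $X\times\RR$. By \eqref{eq:movie}, $\cF$ is non-characteristic for $\{s=a\}$, so this operation only adds covectors with $\xi=0$ and $\tau\leq0$ to those of $\ms(\cF)$. Thus $\tau\leq-h(x,\xi)$ at each point of $\ms(\cF')$ with $\xi\neq0$ and $[x,\xi]\notin Z$.

We apply Tamarkin's estimate for non-proper direct images \cite[Theorem 1.16]{GS}: every point of $\ms(\pi_!\cF')$ is a limit of points $(x_i,\xi_i)$ with $(x_i,\xi_i,s_i,\tau_i)\in\ms(\cF')$ and $\tau_i\to0$. If the limit $(x,\xi)$ had $\xi\neq0$ and $[x,\xi]\notin Z$, we would get $\limsup\tau_i\leq-h(x,\xi)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $(F_s)$ be a non-negative family with $\MS(F_s)$ compact, and let $F'$ be any sheaf. Let $a<b$ lie in $I$. If $\MS(F_s)\cap\MS(F')=\emptyset$ for $a\leq s<b$, then continuation induces an isomorphism
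\[
\Hom(F_b,F')\longrightarrow\Hom(F_a,F').
\]
\end{lemma}

\begin{proof}
By compactness, the disjointness holds on $J=(a',b)$ for some $a'<a$ in $I$. On $X\times J$ consider $\cH=\cHom(\cF,\pi^!F')$. By \eqref{eq:movie} and (S2), its microsupport has no non-zero covector with $\xi=0$.

Choose a compact set $K\subset X$ containing the projections of $\MS(F_s)$ for $s\in[a',b]$, and a relatively compact open set $U\supset K$. Over $X\setminus K$ the microsupport of $\cH$ lies in $\{\tau=0\}$, so there $\cH$ is pulled back from $X\setminus K$. Consider the triangle
\[
\cH_{U\times J}\longrightarrow\cH\longrightarrow\cH_{(X\setminus U)\times J}.
\]
The last term is pulled back from $X$. The first has proper support over $J$, agrees with $\cH$ over $U$, and is a pull-back over $X\setminus K$. By (S3), both have locally constant direct image under $q:X\times J\to J$. Hence so does $\cH$.

By \eqref{eq:slice} and adjunction, $\Gamma((a',c);q_*\cH)\cong\Hom(F_c,F')[1]$ for $a'<c\leq b$. Restriction from $(a',b)$ to $(a',a)$ is the map in the statement, and it is an isomorphism.
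\end{proof}

\subsection{Quantizing a Legendrian without chords}\label{sub:quant}

For a closed Legendrian $Z\subset S^*X$, let $\mu sh(Z)$ be the category of microlocal sheaves on $Z$. A sheaf $F$ with $\MS(F)\subset Z$ has a microlocalization $\mu F\in\mu sh(Z)$.

The category $\mu sh(Z)$ always contains a simple object. Indeed, over $\FF_2$ the microlocal sheaves on $Z$ are local systems twisted by a map from $Z$ to $B\mathrm{Pic}(\FF_2)=B\ZZ=S^1$, which represents the Maslov class \cite{Gu, NS}. After extension of scalars to $\kk$ the twist factors through the loop $S^1\to B\mathrm{Pic}(\kk)$ defined by $\kk[1]$. This loop is null-homotopic because $\kk[1]\cong\kk$. Periodic coefficients are used in this way in \cite{Gu}.

We need the doubling theorem, due to Guillermou \cite{Gu} and Nadler--Shende \cite{NS}, in the form given by Kuo--Li \cite[Section 4]{KL}. For all sufficiently small $\delta>0$ there is a functor $w$ from $\mu sh(Z)$ to sheaves on $X$ with the following properties.
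\begin{enumerate}
\item[(D1)] $\MS(wV)\subset\phi_{-\delta}(Z)\sqcup\phi_\delta(Z)$, and along each copy of $Z$ the microstalks of $wV$ are those of $V$, up to shift.
\item[(D2)] There is a natural isomorphism $\Hom(F,wV)\cong\Hom(\mu F,V)$ for sheaves $F$ with $\MS(F)\subset Z$.
\end{enumerate}
The sheaf $wV$ is supported near the front of $Z$, so it does not matter whether $X$ is compact. The theorem is usually stated for analytic $Z$. The smooth case follows from \cite{GKS}, since every closed Legendrian is contact isotopic to an analytic one \cite{GPS}.

\begin{lemma}\label{lem:quant}
Let $\Lambda_0\subset S^*X$ be a closed Legendrian without chords. Then there is a sheaf $F$ with $\MS(F)=\Lambda_0$ that is simple along $\Lambda_0$.
\end{lemma}

\begin{proof}
The Legendrians $\Lambda_s=\phi_s(\Lambda_0)$, $s\in\RR$, are pairwise disjoint. Double a simple object of $\mu sh(\Lambda_0)$ and move it by the Reeb flow. For some $\epsilon>0$ this gives a sheaf $W_\epsilon$ that is simple along its microsupport $\Lambda_0\sqcup\Lambda_\epsilon$.

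Choose a smooth family of cut-off functions $\chi_s:S^*X\to[0,1]$, $s>0$, with $\chi_s=1$ near $\Lambda_s$ and $\chi_s=0$ near $\Lambda_0$, and with compact support locally uniformly in $s$. The Hamiltonian $\chi_sh$ extends $W_\epsilon$ to a non-negative family $(W_s)$ with $\MS(W_s)=\Lambda_0\sqcup\Lambda_s$. Put $F=W_\infty$. Lemma \ref{lem:limit} gives $\MS(F)\subset\Lambda_0$.

The Legendrians $\Lambda_s$ may accumulate on $\Lambda_0$, so we must check that the limit does not change the microstalks. Apply the doubling theorem to $Z=\Lambda_0\sqcup\Lambda_\epsilon$, with $\delta<\epsilon/2$. Let $V\in\mu sh(\Lambda_0)$ be arbitrary and extend it by zero on $\Lambda_\epsilon$. By (D1), $\MS(wV)\subset\Lambda_{-\delta}\sqcup\Lambda_\delta$, which is disjoint from $\MS(W_s)$ for all $s\geq\epsilon$. Lemma \ref{lem:deform} shows that
\[
\Hom(F,wV)=\varprojlim_s\Hom(W_s,wV)\longrightarrow\Hom(W_\epsilon,wV)
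\]
is an isomorphism. Both $F$ and $W_\epsilon$ have microsupport in $Z$. By (D2) and the Yoneda lemma, $\mu W_\epsilon\to\mu F$ is an isomorphism over $\Lambda_0$.
\end{proof}

\section{Non-vanishing at infinity}\label{sec:nonvanish}

\subsection{Proof of Theorem \ref{thm:nonvanish}}

The following lemma is a variant of the duality argument for the existence of chords; compare \cite{EES} and its sheaf-theoretic version in \cite{Li}.

\begin{lemma}\label{lem:compact}
Let $N$ be a constructible sheaf on $X$ with compact support. Suppose that $\phi_s(\MS(N))\cap\MS(N)=\emptyset$ for all $s>0$, and that $\Hom(N,\DD L)=0$ for every local system $L$. Then $N=0$.
\end{lemma}

\begin{proof}
Let $(N_s)$ be the Reeb family of $N$. By Lemma \ref{lem:limit}, $N_\infty$ is a local system. By Lemma \ref{lem:deform},
\[
\Hom(N_\infty,\DD L)\cong\Hom(N,\DD L)=0
\]
for every local system $L$. Taking $L=\DD N_\infty$, we see that the biduality map $N_\infty\to\DD\DD N_\infty$ vanishes. This map is injective on the cohomology of stalks, so $N_\infty=0$.

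For $s>0$, (S2) and the compactness of the support give
\[
\Hom(N,N_s)\cong\Gamma_c\big(X;\cHom(N,\kk_X)\otimes N_s\big),
\]
compatibly with continuation. The right-hand side commutes with colimits, so $\varinjlim_s\Hom(N,N_s)=0$. It follows that the continuation map $N\to N_s$ vanishes for some $s>0$.

On the other hand, $\MS(N_r)$ is disjoint from $\MS(N_s)$ for $0\leq r<s$. By Lemma \ref{lem:deform}, the map $\Hom(N_s,N_s)\to\Hom(N,N_s)$ is an isomorphism. It sends the identity to the continuation map. Hence $N_s=0$. The functor $N\mapsto N_s$ is an equivalence \cite{GKS}, so $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvanish}]
Let $F$ be given by Lemma \ref{lem:quant}, and let $(F_s)$ be its Reeb family. Local systems form a presentable category closed under colimits, so their inclusion into all sheaves has a right adjoint $\rho$. Define $P$ and $G$ by the triangles
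\[
P\longrightarrow F\longrightarrow F_\infty,\qquad\qquad \rho F\longrightarrow F\longrightarrow G.
\]
Both $F_\infty$ and $\rho F$ are local systems. So $P$ and $G$ are simple with microsupport $\Lambda_0$, and the cone of the composite $P\to G$ is a local system.

For $F'$ as in part (1), Lemma \ref{lem:deform} shows that $\Hom(F_\infty,F')\to\Hom(F,F')$ is an isomorphism. This proves (1). Part (2) is the defining property of $\rho$.

Suppose that $P$ has compact support. Since $X$ is not compact, some stalk vanishes, and $P$ is constructible by Lemma \ref{lem:finite}. Part (1) applies to all local systems. Lemma \ref{lem:compact} then gives $P=0$, contradicting $\MS(P)=\Lambda_0$.

Suppose that $G$ has compact support. It is likewise constructible, and $\Hom(\DD G,\DD L)\cong\Hom(L,G)=0$ for every local system $L$. The microsupport of $\DD G$ is the antipodal image of $\Lambda_0$. This Legendrian has no chords for the Hamiltonian $h(x,-\xi)$, whose flow is conjugate to $\phi_{-s}$ by the antipodal map. Lemma \ref{lem:compact}, applied to that Hamiltonian, gives $\DD G=0$. This is again a contradiction.
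\end{proof}

\subsection{Covers with two ends}

When $X$ is a cylinder we will need to know that $P$ and $G$ survive at opposite ends.

\begin{lemma}\label{lem:ends}
In Theorem \ref{thm:nonvanish}, suppose that $X$ is diffeomorphic to $S\times\RR$ with $S$ closed. Then $P$ is non-zero near one end of $X$ and $G$ is non-zero near the other.
\end{lemma}

\begin{proof}
Both sheaves are local systems near each end, and each is non-zero near at least one end. If the conclusion fails, they therefore both vanish near the same end, say $-\infty$. The cone of $P\to G$ is then a local system with a zero stalk, so $P\cong G$. By Lemma \ref{lem:finite}, $P$ is constructible.

Let $L$ be the local system on $X$ that agrees with $P$ on $S\times[c,\infty)$, for $c$ large. It is non-zero and of finite rank. Let $L^\vee$ be its dual and put $N=L^\vee\otimes P$. Then
\[
\Gamma(X;N)=\Hom(L,G)=0,\qquad \Gamma_c(X;N)^\vee=\Hom(P,\DD L^\vee)=0.
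\]
But $N$ vanishes near $-\infty$, so the cone of $\Gamma_c(X;N)\to\Gamma(X;N)$ is $\Gamma(S\times[c,\infty);N)=\Hom(L,L)$. This is non-zero, a contradiction.
\end{proof}

\subsection{A product formula}

\begin{lemma}\label{lem:product}
Let $M$ be a contractible manifold covered by contractible open sets $U_1$ and $U_2$. Let $P'$ and $G'$ be sheaves on $M$. Suppose that $P'|_{U_2}$ is locally constant with stalk $A$, that $G'|_{U_1}$ is locally constant with stalk $A'$, and that
\[
\Hom(P',A'_M)=0=\Hom(A_M,G').
\]
Then $\Hom(P',G')\cong\Hom(A,A')[-1]$.
\end{lemma}

\begin{proof}
The two restrictions are constant. The set $U_{12}=U_1\cap U_2$ is acyclic by the Mayer--Vietoris sequence. Hence the morphisms between the constant sheaves with stalks $A$ and $A'$ over any of $U_1$, $U_2$ and $U_{12}$ are given by $\Hom(A,A')$, compatibly with restriction.

In the Mayer--Vietoris triangle for $\Hom(P',A'_M)$, restriction from $U_2$ to $U_{12}$ is thus an isomorphism. We deduce that
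\[
\Hom(P'|_{U_1},G'|_{U_1})\cong\Hom(P'|_{U_1},A'_{U_1})\cong\Hom(P',A'_M)=0.
\]
In the same way, $\Hom(P'|_{U_2},G'|_{U_2})\cong\Hom(A_M,G')=0$. The Mayer--Vietoris triangle for $\Hom(P',G')$ now identifies it with $\Hom(P'|_{U_{12}},G'|_{U_{12}})[-1]\cong\Hom(A,A')[-1]$.
\end{proof}

\section{Chords in non-positive curvature}\label{sec:curvature}

\subsection{Distant translates of a convex set}

Let $\Gamma=\pi_1(B)$ and let $\Gamma_0\subset\Gamma$ be small. We use the basic geometry of $\wt B$ from \cite{Ba, BH}, in particular the convexity of the distance to a closed convex set.

The group $\Gamma_0$ acts cocompactly on a non-empty closed convex set $C_0\subset\wt B$. In case (a) take $C_0=Y$. In case (b) take the closed convex hull of an orbit, which lies at bounded distance from that orbit \cite{Bo}. In both cases $\wt B/\Gamma_0$ is not compact. Fix $r>0$, and let $C$ be the closed $r$-neighbourhood of $C_0$. It is again convex and $\Gamma_0$-cocompact.

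\begin{definition}
Let $O$ and $O'$ be components of $\wt B\setminus C$, possibly equal. We say that $O$ \emph{faces} $O'$ if for every $R>0$ there is $g\in\Gamma$ with
\begin{equation}\label{eq:face}
d(C,gC)>R,\qquad gC\subset O,\qquad C\subset gO'.
\end{equation}
\end{definition}

Replacing $g$ by $g^{-1}$ shows that this relation is symmetric.

\begin{lemma}\label{lem:hyperbolic}
In case (b), every component of $\wt B\setminus C$ faces every component.
\end{lemma}

\begin{proof}
Work in the visual compactification of $\wt B$. Extend a shortest segment from $C$ to a point of $O$ to a geodesic ray. The distance to $C$ grows linearly along this ray, so its endpoint is not in the closure of the $(R+1)$-neighbourhood of $C$. Choose a truncated cone neighbourhood $V$ of the endpoint that misses this closure. The set $V\cap\wt B$ is connected and meets the ray, so it lies in $O$. Choose $V'$ in the same way for $O'$.

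The pairs of fixed points of non-trivial elements of $\Gamma$ are dense in $\partial\wt B\times\partial\wt B$. So some $\gamma\in\Gamma$ has its attracting point in $V$ and its repelling point in $V'$. The closure of $C$ is compact and contains neither point. For large $k$ we therefore have $\gamma^kC\subset V$ and $\gamma^{-k}C\subset V'$. The element $g=\gamma^k$ satisfies \eqref{eq:face}.
\end{proof}

In case (a) the normal exponential map of $Y$ is a diffeomorphism. Thus $\wt B\setminus C$ is connected if $Y$ has codimension at least two, and it has two components if $Y$ is a hypersurface.

\begin{lemma}\label{lem:geodesic}
In case (a), if $\wt B\setminus C$ is connected then it faces itself. Otherwise its two components face each other.
\end{lemma}

\begin{proof}
Let $u=d(\cdot,Y)$. This function is convex, and off $Y$ it is smooth with unit gradient. Fix $R>0$ and put $R'=R+2r$.

We first claim that there is $c>0$ such that
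\begin{equation}\label{eq:slope}
|\nabla(u|_{gY})|\geq c\quad\text{on }gY\cap\{u\geq R'+1\}\qquad\text{whenever }d(Y,gY)\leq R'.
\end{equation}
For such $g$, the convex function $u|_{gY}$ has infimum at most $R'$, so it has no critical point on $\{u\geq R'+1\}$. Along its downward gradient flow the values tend to the infimum and the norm of the gradient does not increase. It is therefore enough to prove the bound on the level $\{u=R'+1\}$. This level is $\Gamma_0$-cocompact, so we may work in a fixed compact subset of it. Only finitely many translates of $Y$ meet that subset, because $Y/\Gamma_0$ is compact. The claim follows by compactness.

Let $v$ be a unit normal vector to $Y$ at a point $y$, and write $\gamma_v$ for the geodesic with initial vector $v$. The geodesic flow of $B$ preserves a finite measure of full support. By Poincar\'e recurrence there are unit vectors $v_i\to v$, times $t_i\to\infty$ and elements $g_i\in\Gamma$ with $g_i^{-1}\dot\gamma_{v_i}(t_i)\to v$.

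The derivative of $u\circ\gamma_{v_i}$ at time $1$ tends to $1$. By convexity, it tends to $1$ uniformly on $[1,\infty)$. The geodesics $t\mapsto g_i\gamma_v(t)$ and $t\mapsto\gamma_{v_i}(t_i+t)$ become uniformly close on $[-1,0]$. Hence
\[
u(g_iy)\to\infty,\qquad u(g_iy)-u(g_i\gamma_v(-1))\to1.
\]
Using convexity once more, we get
\begin{equation}\label{eq:normal}
\langle\nabla u(g_iy),\,g_iv\rangle\longrightarrow1.
\end{equation}
Since $g_iv$ is normal to $g_iY$, the gradient of $u|_{g_iY}$ at $g_iy$ tends to zero. By \eqref{eq:slope}, $d(Y,g_iY)>R'$ for large $i$, and so $d(C,g_iC)>R$. This proves the first assertion.

Now let $Y$ be a hypersurface, with open sides $Y_+$ and $Y_-$, and let $v$ point into $Y_+$. For large $i$ the geodesic $\gamma_{v_i}$ lies in $Y_+$ at time $1$ and then moves away from $Y$. So $g_iy\in Y_+$, and hence $g_iC\subset Y_+\setminus C$. By \eqref{eq:normal}, the shortest segment from $g_iy$ to $Y$ starts transversely into $g_iY_-$. It cannot meet the totally geodesic hypersurface $g_iY$ a second time, so it ends in $g_iY_-$. Hence $C\subset g_i(Y_-\setminus C)$.
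\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Give $Q$ a real-analytic structure. After moving both $\Lambda$ and the contact form by a contact isotopy, we may assume that $\Lambda$ is analytic.

Let $\Gamma_0$ be a small subgroup containing the image of $\pi_1(\Lambda)$. Put
\[
H=f_*^{-1}(\Gamma_0)\subset\pi_1(Q),\qquad X=\wt Q/H,
\]
and write $p$ for the covering $\wt Q\to X$ and for the induced covering of cosphere bundles. The manifold $X$ is a bundle with compact fibre over $\wt B/\Gamma_0$, so it is not compact. The Legendrian $\Lambda$ lifts diffeomorphically to some $\Lambda_0\subset S^*X$. A chord of $\Lambda_0$ projects to a chord of $\Lambda$, so we may assume that $\Lambda_0$ has none. Let $P$ and $G$ be the sheaves constructed in Theorem \ref{thm:nonvanish}, and put $\wt\Lambda=p^{-1}(\Lambda_0)$.

The lifted map $\tilde f:\wt Q\to\wt B$ is a fibre bundle over a contractible base, hence trivial. Its fibre is contractible because $\wt Q$ is. Choose $r$ so large that the front of $\wt\Lambda$ lies in $\tilde f^{-1}(C)$. For each component $O$ of $\wt B\setminus C$, the sheaves $p^*P$ and $p^*G$ are locally constant on the connected set $\tilde f^{-1}(O)$. Denote their stalks there by $P_O$ and $G_O$.

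\smallskip
\emph{Step 1: there are components $O$ and $O'$ that face each other, with $P_O\neq0$ and $G_{O'}\neq0$.} The set $\tilde f^{-1}(C)/H$ is compact. By Theorem \ref{thm:nonvanish}(3), some $P_O$ and some $G_{O'}$ are non-zero. Lemmas \ref{lem:hyperbolic} and \ref{lem:geodesic} finish this step unless we are in case (a) and $Y$ is a hypersurface. In that case we need $O\neq O'$. If an element of $\Gamma_0$ exchanges the sides of $Y$, then both sheaves are non-zero on both sides. Otherwise $\wt B/\Gamma_0\cong(Y/\Gamma_0)\times\RR$. Then $X\cong S\times\RR$ with $S$ closed, and Lemma \ref{lem:ends} applies.

\smallskip
\emph{Step 2: a contractible cover.} Fix $R>0$, choose $g\in\Gamma$ as in \eqref{eq:face}, and put $\eta=d(C,gC)$. Define open subsets of $\wt B$ by
\[
V_1=\{x: d(x,C)<d(x,gC)+\eta\},\qquad V_2=\{x: d(x,gC)<d(x,C)+\eta\}.
\]
They cover $\wt B$. As $x$ moves along the shortest segment to $C$, the function $d(x,C)$ decreases at unit speed, so $d(x,C)-d(x,gC)$ does not increase. Thus $V_1$ deformation retracts onto $C$ and is contractible. It contains $C$ and is disjoint from $gC$, so $V_1\subset gO'$. In the same way, $V_2$ is contractible and $V_2\subset O$. The sets $U_i=\tilde f^{-1}(V_i)$ form a cover of $\wt Q$ by two contractible open sets.

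\smallskip
\emph{Step 3: the chord.} The fibre of $f$ is connected, so $g$ lifts to an element of $\pi_1(Q)$, which we also denote by $g$. Put
\[
P'=p^*P,\qquad G'=g_*p^*G.
\]
Then $P'$ is locally constant on $U_2$ with stalk $P_O$, and $G'$ is locally constant on $U_1$ with stalk $G_{O'}$. For any $\kk$-module $A$, the sheaves $p_*A_{\wt Q}$ and $p_!A_{\wt Q}$ are local systems. Parts (1) and (2) of Theorem \ref{thm:nonvanish} give
\[
\Hom(P',A_{\wt Q})=\Hom(P,p_*A_{\wt Q})=0,\qquad \Hom(A_{\wt Q},G')\cong\Hom(p_!A_{\wt Q},G)=0.
\]
By Lemma \ref{lem:product} and \eqref{eq:field},
\begin{equation}\label{eq:nonzero}
\Hom(P,p_*G')=\Hom(P',G')\cong\Hom(P_O,G_{O'})[-1]\neq0.
\end{equation}

The set $p(g\wt\Lambda)$ is a union of components of the preimage of $\Lambda$ in $S^*X$, so it is closed. Locally $p_*G'$ is a product over the sheets of $p$, and (S1) gives $\MS(p_*G')\subset p(g\wt\Lambda)$. By \eqref{eq:nonzero} and Theorem \ref{thm:nonvanish}(1), the Legendrian $\phi_s(\Lambda_0)$ meets $p(g\wt\Lambda)$ for some $s\geq0$. Since $\wt\Lambda$ is $H$-invariant, there is a Reeb trajectory of length $s$ from $\wt\Lambda$ to $g\wt\Lambda$. Its projection to $\wt B$ joins $C$ to $gC$, so $s>0$. Its projection to $S^*Q$ is a chord of $\Lambda$.
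\end{proof}

\begin{remark}
Reeb trajectories project to $\wt B$ with bounded speed, and $R$ was arbitrary. The proof therefore shows more: either $\Lambda_0$ has a chord, or $\Lambda$ has chords of arbitrarily large length.
\end{remark}

\subsection{Proof of Theorem \ref{thm:examples}}

\begin{proof}
Let $n=\dim Q$, and let $H\subset\pi_1(Q)$ be the image of $\pi_1(\Lambda)$. It is finitely generated.

(1) The group $H$ is free abelian of rank at most $n-1$. By the flat torus theorem \cite[Chapter II.7]{BH}, it acts cocompactly on a flat of that dimension in $\wt Q$. So $H$ is small, and Theorem \ref{thm:main} applies with $f$ the identity.

(2) An amenable subgroup of $\pi_1(Q)$ is virtually abelian \cite{AB}. It therefore acts cocompactly on a flat \cite[Corollary II.7.2]{BH}. This flat is not all of $\wt Q$ because $Q$ is not flat. So $H$ is small again.

(3) We may replace $Q$ by a finite cover and $\Lambda$ by a component of its preimage, since chords project to chords. In particular we may assume that $Q$ is orientable. By the tameness theorem \cite{Ag, CG} and Canary's covering theorem \cite{Ca}, a finitely generated subgroup of $\pi_1(Q)$ is either quasiconvex or contains, with finite index, the fibre group of a fibration $f:Q'\to S^1$ of a finite cover $Q'$.

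In the first case $H$ is small. In the second, the fibre group has finite index in $H\cap\pi_1(Q')$, so the image of $H\cap\pi_1(Q')$ in $\pi_1(S^1)$ is trivial. The trivial subgroup is small, with $Y$ a point of $\RR$. Theorem \ref{thm:main} applies to $f$ and to the corresponding component of the preimage of $\Lambda$ in $S^*Q'$.
\end{proof}

\section{The remaining cases}\label{sec:remaining}

Two steps of the proof restrict the Legendrian.

The first is the passage to a non-compact cover. If the image of $\pi_1(\Lambda)$ has finite index, then $\Lambda$ has compact lifts only in closed covers $X$. For a Legendrian without chords the sheaf $P$ can still be constructed on such a cover. Lemmas \ref{lem:finite} and \ref{lem:compact} then show that all of its stalks have infinite rank, although its microstalks have rank one. We do not know how to exclude such a sheaf.

The second is the separation of two lifts by contractible sets in Lemma \ref{lem:product}. Theorem \ref{thm:nonvanish} holds for every subgroup of infinite index, but we obtain this separation only from convexity in the base of a fibration. For hyperbolic three-manifolds, tameness shows that this covers every finitely generated subgroup of infinite index. There the first restriction is the only one, and a counterexample to the chord conjecture would have to carry a finite-index subgroup of $\pi_1(Q)$.

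\end{document}
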